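\documentclass[11pt,twoside]{article}
\usepackage{amsfonts,amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\def\F{\mathbb F}
\def\C{\mathbb C}
\def\R{\mathbb R}
\def\Q{\mathbb Q}
\def\Z{\mathbb Z}
\def\PP{\mathbb P}
\def\E{\mathsf E}
\def\Prob{\mathsf P}
\def\SL{{\rm SL}}
\def\GL{{\rm GL}}
\def\PGL{{\rm PGL}}
\def\Mat{{\rm Mat}}
\def\tr{{\rm tr}}
\def\cF{\mathcal F}
\def\hh{\widehat h}
\def\le{\leqslant}
\def\ge{\geqslant}

\title{On growth rate in linear groups, a polynomial Kesten theorem and sum-product type implications}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a finite set $A$ generating a Zariski dense subgroup of a simple complex algebraic group satisfies $|A^n|\ge |A|^{cn}$ for all $n$, where $c>0$ depends only on the dimension. This is optimal up to the value of $c$. Iterating a Helfgott type product theorem gives $|A|^{n^c}$, and uniform exponential growth gives $(1+c)^n$.

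We also prove a polynomial form of Kesten's theorem for linear groups over any field: the norm of convolution by a probability measure lies between $\beta$ and $O(\beta^c)$, where $\beta$ is the largest mass of a coset of an amenable subgroup. A similar bound holds for actions of complex semisimple groups on varieties.

Applications include a product theorem for two sets of unrelated sizes, the optimal order of the diameter of Cayley graphs modulo almost all primes, an $\ell^s$ version of rapid decay for cocompact lattices, and incidence and sum-product type estimates for M\"obius maps with a power saving independent of the size of the grid.
\end{abstract}

\section{Introduction and main results}

How fast do the powers of a finite set of matrices grow? Most of what is known about large sets comes from the following theorem. It was found by Helfgott \cite{H} for $\SL_2(\F_p)$ and extended by Breuillard, Green and Tao \cite{BGT} and by Pyber and Szab\'o \cite{PS}.

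\begin{theorem}[Product theorem]\label{t:prod}
There is $\delta=\delta(d)>0$ such that a symmetric generating set $A$ of $\SL_d(\F_p)$ satisfies $|A^3|\ge|A|^{1+\delta}$ or $A^3=\SL_d(\F_p)$. The former inequality also holds for finite symmetric sets generating a Zariski dense subgroup of $\SL_d(\C)$.
\end{theorem}

Here $A^n$ is the set of products of $n$ elements of $A$. All measures below are finitely supported probability measures. Unless indicated otherwise, the positive constants $c,C$ and those implied by $\ll$, $\gg$, $O(\cdot)$ depend only on the dimension of the ambient algebraic group.

Rudnev and Shkredov \cite{RS} obtained a good explicit $\delta$ for $\SL_2(\F_p)$ and studied the relation between growth in groups and incidence estimates. However, no value of $\delta$ can give the right rate for long products: iteration yields $|A^n|\ge|A|^{n^c}$ with some $c<1$, while the trivial upper bound is $|A|^n$.

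A separate line of work gives an exponent linear in $n$. Eskin, Mozes and Oh \cite{EMO} proved uniform exponential growth, and Breuillard's strong Tits alternative \cite{Br2} gives $|A^n|\ge(1+c)^n$ for all Zariski dense generating sets in $\SL_d(\C)$. This bound does not improve with the size of $A$.

The estimate $|A^n|\ge|A|^{cn}$, which contains both, is called \emph{uniform product set growth}. It is known in free groups, by Razborov \cite{Raz} and Safin \cite{Saf}, and in groups with suitable actions on hyperbolic spaces, see Delzant and Steenbock \cite{DS}. As far as we know it has been open even in $\SL_2(\C)$. Our first result proves it in every simple complex group.

\begin{theorem}\label{t:growth}
Let $G$ be a connected almost simple algebraic group over $\C$, for instance $\SL_d(\C)$. If a finite set $A\subset G$ generates a Zariski dense subgroup, then
\[
|A^n|\ge |A|^{cn}\qquad\mbox{for all }n\ge1 .
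\]
Moreover, there is $N=O(1)$ such that, if $1\in A$, then $|A^NB|\ge|A|^c|B|$ for every finite $B\subset G$.
\end{theorem}

This has the following consequence for Cayley graphs. By counting words, the bound is optimal up to the implied constant, which does not depend on $A$.

\begin{corollary}\label{c:diam}
Let $A\subset\SL_d(\Q)$ be a finite symmetric set which contains $1$ and generates a Zariski dense subgroup. For all but $O_A(\sqrt x)$ primes $p\le x$, the Cayley graph of $\SL_d(\F_p)$ with respect to $A$ has diameter $\ll\log p/\log|A|$.
\end{corollary}

The exceptional primes depend on $A$. Our method uses heights, and gives nothing for an arbitrary generating set of a given finite group.

\medskip
Theorem \ref{t:growth} comes from a spectral estimate. If a group $G$ acts on a set $X$ and $\mu$ is a measure on $G$, put
\[
\|\mu\|_X:=\sup\ \sum_{g\in G}\mu(g)\sum_{x\in X}f_1(x)f_2(gx),
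\]
the supremum being over finitely supported $f_1,f_2\ge0$ of unit $\ell^2$ norm. This is the norm of the averaging operator on $\ell^2(X)$. For the action of $G$ on itself we write $\|\mu\|$. By the theorem of Kesten \cite{Kes}, a measure on an amenable group has norm $1$. Hence $\|\mu\|\ge\mu(gH)$ for every coset of an amenable subgroup $H$. We show that in linear groups this is, up to a power, the only way for the norm to be large.

\begin{theorem}\label{t:kesten}
Let $\F$ be any field and $\mu$ a measure on $\GL_d(\F)$. Let $\beta$ be the maximum of $\mu(gH)$ over cosets of amenable subgroups $H$. Then
\[
\beta\le\|\mu\|\ll\beta^{c}.
\]
\end{theorem}

In characteristic zero, amenable here means virtually solvable. The closest earlier results are the uniform spectral gaps of Breuillard \cite{Br2} and of Becker and Breuillard \cite{BB1}, which bound the norm away from $1$; see \cite{BB2} for their applications to finite groups. Theorem \ref{t:kesten} concerns the other end of the range, where $\beta$ is small.

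By the Cauchy--Schwarz inequality, a measure $\mu$ supported on $A$ satisfies
\begin{equation}\label{e:cs}
|AB|\ge\|\mu\|^{-2}|B|
\end{equation}
for every finite $B$. Taking $\mu$ uniform gives a product theorem for two sets.

\begin{corollary}\label{c:asym}
Let $A,B\subset\GL_d(\F)$ be finite and non-empty, with $|AB|\le K|B|$. Then $|A\cap gH|\gg K^{-C}|A|$ for some coset of an amenable subgroup $H$.
\end{corollary}

For $\F=\C$ and $B=A$ this is in \cite{BGT}. Arguments of Balog--Szemer\'edi--Gowers type extend it to larger $B$, with a loss that grows with $\log|B|/\log|A|$. In Corollary \ref{c:asym} the size of $B$ plays no role.

Another consequence concerns Valette's conjecture, that cocompact lattices in semisimple Lie groups have the rapid decay property. See \cite{Ch} for a survey of the known cases. The conjecture is the case $s=2$ of the next inequality, and the case $s=1$ is trivial. We obtain some $s>1$, for all these lattices.

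\begin{corollary}\label{c:rd}
There is $s=s(d)>1$ with the following property. Let $\Gamma$ be a cocompact lattice in a connected semisimple subgroup of $\SL_d(\R)$, with a fixed word metric. If $f$ is supported in the ball of radius $R\ge1$, then $\|f*\varphi\|_2\ll_\Gamma R^{d}\,\|f\|_s\|\varphi\|_2$ for all $\varphi\in\ell^2(\Gamma)$.
\end{corollary}

\subsection*{More on group actions}

Elekes' theorem on rich lines in grids is a statement about the affine group acting on the line. Its versions for few lines and a large grid, by Murphy \cite{Mur} and in the appendix of \cite{RS}, deteriorate as the grid grows. Some loss is unavoidable, since the affine group is amenable. For semisimple groups there is none.

\begin{theorem}\label{t:action}
Let a connected semisimple algebraic group $G$ over $\C$ act algebraically on a variety $X$, with no point fixed by the whole group. If a measure $\mu$ gives mass at most $\beta$ to every coset of a proper algebraic subgroup, then $\|\mu\|_X\ll\beta^c$.
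\end{theorem}

The constants do not depend on $X$. For a set $L$ of M\"obius maps, let $I(U\times V,L)$ be the number of triples $(x,y,g)\in U\times V\times L$ with $g(x)=y$.

\begin{corollary}\label{c:mob}
Let $L\subset\PGL_2(\C)$ be finite, and suppose that for all $x,y\in\PP^1(\C)$ at most $M$ of its members send $x$ to $y$. Then for all finite $U,V\subset\PP^1(\C)$,
\begin{equation}\label{e:mob}
I(U\times V,L)\ll M^c|L|^{1-c}\sqrt{|U||V|}.
\end{equation}
Consequently, for all finite $A\subset\C$ and $B\subset\C^*$,
\begin{equation}\label{e:sp}
|B+A|\cdot|B^{-1}+A|\gg|A|^c|B|^2 .
\end{equation}
\end{corollary}

Incidence bounds for such hyperbolas were given in \cite{Bou}, \cite{Sh}, \cite{RW}, among other papers. For general sets, they give a fixed power saving when $|L|$ is at least a fixed power of the size of the grid. In \eqref{e:sp} the set $B$ may be arbitrarily large compared with $A$. By amenability, the analogous inequality for $|B+A|\cdot|BA|$ is false.

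\medskip
Let us outline the proof. If $\mu$ has large norm on projective space, a variational problem produces a random matrix $g$ and random points $Y$ and $Z=gY$, such that $g$ is nearly independent of each point separately. Fix a place of the field of definition. A matrix which is large at this place contracts projective space. Near independence shows that this is much less likely than it is for several copies of $g$ to have a small determinant, as vectors in the space of matrices. The product formula bounds the total contribution of small determinants by the height. So the height is at most a small multiple of itself, plus a small constant, which contradicts Breuillard's height gap theorem \cite{Br1}.

The use of normalised heights for growth is due to Breuillard, and his theorem is the one deep input to the spectral estimates. They do not use Theorem \ref{t:prod} or any sum-product bound. Our notion of near independence is hypercontractivity, as in Ahlswede and G\'acs \cite{AG}, and we exploit it by Dudley's chaining. The general plan of passing to an extremal configuration and then summing local estimates by the product formula was, to our recollection, used in a 2026 preprint of OpenAI on pinned distances in the plane.

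\section{The action on projective space}

In this section $\F$ is algebraically closed, $d\ge2$, $D=d^2$ and $\PP=\PP^{d-1}(\F)$. Hyperplanes in the space $\Mat_d$ of matrices are linear. Everything stated above will follow from the next theorem.

\begin{theorem}\label{t:core}
Let $\mu$ be a measure on $\SL_d(\F)$ giving mass at most $\beta$ to every hyperplane of $\Mat_d$. In characteristic $p$, assume the same for every set $a\,\SL_d(\overline{\F}_p)\,b$ with $a,b\in\GL_d(\F)$. Then $\|\mu\|_{\PP}\ll\beta^c$.
\end{theorem}

\subsection{Background}

\emph{Norms.} Let $\check\mu(g)=\mu(g^{-1})$. The measure $\sigma=\check\mu*\mu$ is symmetric and $\|\sigma^{*j}\|_X=\|\mu\|_X^{2j}$. If there is an equivariant map $X\to X'$, then
\begin{equation}\label{e:herz}
\|\mu\|_X\le\|\mu\|_{X'} .
\end{equation}
To see this well-known inequality, replace $f_1,f_2$ by their $\ell^2$ norms on the fibres and apply Cauchy--Schwarz.

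\medskip\noindent
\emph{Heights.} Let $\mathbb K$ be a global field, that is a finite extension of $\Q$ or $\F_p(T)$. Put $\iota=1$ in the first case and $\iota=0$ in the second. The places $v$ of $\mathbb K$ carry the usual weights $n_v>0$, normalised so that heights do not change under extension of $\mathbb K$. The archimedean weights add up to $\iota$, and $\sum_vn_v\log|x|_v=0$ for $x\ne0$.

On $\mathbb K_v^d$ we use the Euclidean norm if $v$ is archimedean and the maximum norm otherwise. Matrices and linear forms get the operator norm. For $g\in\SL_d$ we have $\|g\|_v\ge1$ and $\|g^{-1}\|_v\le\|g\|_v^{d-1}$. For $g\in\SL_d(\mathbb K)$ and a finite $Q\subset\SL_d(\mathbb K)$ put
\[
h(g)=\sum_vn_v\log\|g\|_v,\qquad R_v(Q)=\inf_{M\ge1}\max_{w\in Q^M}\|w\|_v^{1/M},\qquad \hh(Q)=\sum_vn_v\log R_v(Q).
\]
The infimum is also the limit as $M\to\infty$. The normalised height $\hh$ is monotone in $Q$ and invariant under conjugation. The trace of an element of $Q^M$ has Weil height at most $M\hh(Q)+\iota\log d$. We abbreviate
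\[
\hh[g_1,\dots,g_r]:=\hh\big(\{g_i^{-1}g_j:\ 1\le i,j\le r\}\big).
\]

\begin{theorem}[Breuillard \cite{Br1}]\label{t:gap}
If a finite set $Q\subset\SL_d(\overline\Q)$ generates a group which is not virtually solvable, then $\hh(Q)\gg1$.
\end{theorem}

A virtually solvable subgroup of $\GL_d(\C)$ has a triangularisable subgroup of index at most some $J=J(d)$, see \cite[3.6 and 10.11]{W}. Fix $r=JD+1$. A coset of a triangularisable group lies in a hyperplane. So the pigeonhole principle and Theorem \ref{t:gap} give, for $g_1,\dots,g_r\in\SL_d(\overline\Q)$,
\begin{equation}\label{e:gap}
\hh[g_1,\dots,g_r]\gg1\quad\mbox{if every $D$ of the $g_i$ are linearly independent.}
\end{equation}

\medskip\noindent
\emph{Neighbourhoods of hyperplanes.} For a place $v$, a linear form $u\ne0$ on $\mathbb K_v^d$ and $t\ge0$, let
\[
N(u,t)=\{x\in\PP^{d-1}(\mathbb K_v):\ |u(x)|_v\le e^{-t}\|u\|_v\|x\|_v\}.
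\]
Let $\cF_v$ be the family of images of these sets under $\GL_d(\mathbb K_v)$. Its Vapnik--Chervonenkis (VC) dimension is $O(1)$, uniformly in $\mathbb K$ and $v$. Indeed, at archimedean places these are semialgebraic sets of bounded complexity. At the other places they are the instances of one quantifier-free formula in the language of valued fields. Algebraically closed valued fields do not have the independence property \cite[Appendix A]{Si}, and applying this to an ultraproduct makes the bound uniform.

We use Haussler's theorem \cite{Ha}: for any measure $m$ and $0<\delta\le1$, a family of VC dimension at most $V$ has a $\delta$-net of size at most $(C_V/\delta)^V$ for the distance $m(F\triangle F')$.

\subsection{Lemmata}

Let $k\ge2$ be an integer and $0<\alpha<1$. A \emph{$(k,\alpha)$-triple} consists of a finitely supported random element $(g,Y,Z)$ of $\SL_d\times\PP\times\PP$ with $Z=gY$, whose marginals we denote by $\nu,m,m'$, and a subset $S$ of the support of $\nu$, subject to three conditions.
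\begin{itemize}
\item[(T1)] For every function $b\ge0$ on $\PP$,
\[
\big\|\E[b(Y)\,|\,g]\big\|_{L^k(\nu)}\le\|b\|_{L^2(m)},\qquad \big\|\E[b(Z)\,|\,g]\big\|_{L^k(\nu)}\le\|b\|_{L^2(m')}.
\]
\item[(T2)] $\nu(S)\ge1-\alpha^k$, and $\sum_x\sqrt{m(x)m'(\gamma x)}\ge\alpha^2$ for every $\gamma\in S$.
\item[(T3)] Each of $g$ and $g^{-1}$ lies in any given hyperplane with probability at most $\alpha^k$.
\end{itemize}
These conditions are preserved by a \emph{change of coordinates} $(g,Y,Z)\to(a_1ga_2,\,a_2^{-1}Y,\,a_1Z)$ with $\det a_1a_2=1$.

\begin{lemma}\label{l:ext}
Let $\mu$ be a symmetric measure on $\SL_d(\F)$ giving mass at most $\alpha^{2k}$ to every hyperplane. If $\|\mu\|_\PP>\alpha$, then there is a $(k,\alpha)$-triple with $\nu\le\alpha^{-k}\mu$.
\end{lemma}

The next lemma says that for large $k$ a family of bounded VC dimension can hardly detect the dependence between $g$ and $Y$.

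\begin{lemma}\label{l:vc}
For every $V$ there are $C_1\ge1$, $k_0$ and a function $\eta(k)$, tending to $0$ as $k\to\infty$, with the following property. Suppose {\rm (T1)} holds with $k\ge k_0$. Let $\cF$ have VC dimension at most $V$, and assign a set $F_\gamma\in\cF$ to each value $\gamma$ of $g$.
\begin{itemize}
\item[(i)] If $m(F_\gamma)\le q$ for all $\gamma\in E$, then $\Prob(g\in E,\,Y\in F_g)\le C_1\nu(E)^{1-1/k}q^{1/4}$.
\item[(ii)] $\Prob(Y\in F_g)\le 2C_1\big(\E\, m(F_g)\big)^{1/8}$.
\item[(iii)] $\E\,\sup_{F\in\cF}\big|\Prob(Y\in F\,|\,g)-m(F)\big|\le\eta(k)$.
\end{itemize}
The same holds with $Z,m'$ in place of $Y,m$.
\end{lemma}

We also need coordinates in which $h$ is controlled by $\hh$. Statements of this kind are standard, compare \cite{Br1}.

\begin{lemma}\label{l:coord}
Let $b_1,\dots,b_D\in\SL_d(\F)$ be a basis of $\Mat_d$. There is $a\in\GL_d(\F)$ such that the following hold for every $x\in\SL_d(\F)$.
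\begin{itemize}
\item[(i)] If $\F$ is the algebraic closure of a global field, then $h(axa^{-1})\ll\hh(\{b_1,\dots,b_D,x\})+\iota$.
\item[(ii)] In characteristic $p$, if all products of $b_1,\dots,b_D,x$ have traces in $\overline\F_p$, then $axa^{-1}\in\SL_d(\overline\F_p)$.
\end{itemize}
\end{lemma}

Below, $g_1,g_2,\dots$ are independent copies of $g$, and $\E[\xi;\,\mathcal A]$ means $\E[\xi1_{\mathcal A}]$. For a triple defined over a global field put
\[
H=\E\big[h(g);\ g\in S\big],\qquad \widehat H=\E\big[\hh[g_1,\dots,g_r];\ g_1,\dots,g_r\in S\big].
\]
A change of coordinates does not affect $\widehat H$.

\begin{lemma}[Main lemma]\label{l:main}
There is $\alpha_0=\alpha_0(d)>0$, and for every $\theta>0$ there is $k=k(d,\theta)$, such that every $(k,\alpha)$-triple over a global field with $\alpha\le\alpha_0$ satisfies
\[
\widehat H\le\theta\,(H+\iota).
\]
\end{lemma}

\subsection{Proofs}

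We begin with the main lemma and Theorem \ref{t:core}, and then prove the other lemmata.

\subsection*{Proof of Lemma \ref{l:main}}

Take $C_1,k_0,\eta$ from Lemma \ref{l:vc} for the families $\cF_v$. Let $k\ge\max\{k_0,64D\}$ and $q_0=(4C_1)^{-8}$, and assume $\alpha_0^4\le q_0$. Implied constants in this proof do not depend on $k$. For a place $v$ define
\[
q_v(t)=\max_{u\ne0}\ \max\{m(N(u,t)),\,m'(N(u,t))\},
\]
a non-increasing function with $q_v(0)=1$, and
\[
\tau_v=\sup\{t\ge0:\ q_v(t)>q_0\},\qquad I_v=\int_{\{t\ge0:\ q_v(t)\ge\alpha^4/4\}}q_v(t)^{8D}\,dt .
\]
Then $\tau_v\le q_0^{-8D}I_v\ll I_v$. We show that the $I_v$ are bounded on average by $H+\iota$, and that the local contribution to $\widehat H$ is a small multiple of $I_v$.

\medskip
{\sf Step 1 -- the product formula.} We claim that
\begin{equation}\label{e:sumI}
\sum_vn_vI_v\ll H+\iota .
\end{equation}
For a basis $\gamma_1,\dots,\gamma_D$ of $\Mat_d$ let
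\[
\Delta_v(\gamma_1,\dots,\gamma_D)=\log\frac{c_v\,\|\gamma_1\|_v\cdots\|\gamma_D\|_v}{|\det(\gamma_1,\dots,\gamma_D)|_v}.
\]
Here the determinant is of size $D\times D$, and $c_v$ is $d^D$ at archimedean places and $1$ elsewhere. Hadamard's inequality gives $\Delta_v\ge0$, and the product formula gives
\begin{equation}\label{e:pf}
\sum_vn_v\Delta_v(\gamma_1,\dots,\gamma_D)=\sum_ih(\gamma_i)+\iota D\log d .
\end{equation}
If there are $u,x$ with $\gamma_ix\in N(u,t)$ for all $i$, then $\Delta_v\ge t$. Indeed, scale $u$ and $x$ to have norm $1$. The form $\gamma\to u(\gamma x)$ is the first coordinate in an orthonormal (for non-archimedean $v$, integral) basis of $\Mat_d$. It has size at most $e^{-t}\|\gamma_i\|_v$ on $\gamma_i$. Now expand the determinant along this coordinate.

Let $q=q_v(t)\ge\alpha^4/4$, and suppose first that $q=m'(N(u,t))$. Then $\Prob(Y\in g^{-1}N(u,t))=q$, so Lemma \ref{l:vc}(ii) gives $\E\,m(g^{-1}N(u,t))\gg q^8$. Hence there is a point $x$ with
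\[
\nu\{\gamma:\ \gamma x\in N(u,t)\}\gg q^8 .
\]
With probability $\gg q^{8D}$ all of $g_1,\dots,g_D$ lie in this set. If instead $q=m(N(u,t))$, the same argument applies to the inverses, as $Y=g^{-1}Z$.

Let $\mathcal A$ be the event that $g_1,\dots,g_D$ lie in $S$ and form a basis, and that their inverses form a basis. By (T2) and (T3) it fails with probability at most $3D\alpha^k\le3D\alpha^{64D}$. For small $\alpha_0$ this is negligible compared with $q^{8D}\gg\alpha^{32D}$. Therefore
\[
q_v(t)^{8D}\ll\Prob\big(\mathcal A\mbox{ and }\Delta_v(g_1,\dots,g_D)+\Delta_v(g_1^{-1},\dots,g_D^{-1})\ge t\big).
\]
Integrate over $t$ and sum over $v$. By \eqref{e:pf} and $h(\gamma^{-1})\le(d-1)h(\gamma)$ we obtain \eqref{e:sumI}. In particular, each $\tau_v$ is finite.

\medskip
{\sf Step 2 -- large matrices are rare.} Fix $v$ and write $\ell(w)=\log\|w\|_v$. If $w\in\SL_d(\mathbb K_v)$ and $\ell(w)\ge2t$, then there are $u,u'$ such that
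\begin{equation}\label{e:contr}
x\notin N(u,t)\ \Longrightarrow\ wx\in N(u',t).
\end{equation}
Indeed, by the Cartan decomposition we may assume that $w$ is diagonal, with $|w_{11}|_v=\|w\|_v$ and $|w_{dd}|_v\le1$. Take $u(x)=x_1$ and $u'(x)=x_d$. For $x\notin N(u,t)$ we have $\|wx\|_v\ge e^t\|x\|_v$ and $|u'(wx)|_v\le\|x\|_v$.

Let $E_t=\{\gamma\in S:\ \ell(\gamma)\ge2t\}$, and for $\gamma\in E_t$ let $N_\gamma,N'_\gamma$ be the two sets in \eqref{e:contr}. Whenever $g\in E_t$, either $Y\in N_g$ or $Z\in N'_g$. So Lemma \ref{l:vc}(i) gives
\[
\nu(E_t)\le2C_1\nu(E_t)^{1-1/k}q_v(t)^{1/4}.
\]
For $t>\tau_v$ we have $q_v(t)\le q_0$, and therefore
\[
\nu(E_t)\le\big(2C_1q_v(t)^{1/4}\big)^k\le2^{-k}q_v(t)^{k/8}\le2^{-k}q_v(t)^{8D}.
\]
Moreover, $E_t$ is empty if $q_v(t)<\alpha^4/4$. For if $\gamma\in E_t$, split the sum in (T2) according to whether $x\in N_\gamma$. Cauchy--Schwarz gives
\[
\alpha^2\le\sqrt{m(N_\gamma)}+\sqrt{m'(N'_\gamma)}\le2\sqrt{q_v(t)} .
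\]
It follows that
\begin{equation}\label{e:tail}
\E\big[(\ell(g)-2\tau_v)_+;\ g\in S\big]=2\int_{\tau_v}^\infty\nu(E_t)\,dt\le2^{1-k}I_v .
\end{equation}

\medskip
{\sf Step 3 -- long words stay small.} Put
\[
\delta(\gamma)=\sup_{F\in\cF_v}|m(\gamma^{-1}F)-m'(F)| .
\]
Given $g=\gamma$, the events $Y\in\gamma^{-1}F$ and $Z\in F$ coincide. Hence Lemma \ref{l:vc}(iii) gives $\E\,\delta(g)\le2\eta(k)$. Let $M$ be a positive integer and $Q=\{g_i^{-1}g_j:\ i,j\le r\}$. Outside an event of probability at most $16rM\eta(k)$ we have $\delta(g_i)\le1/(8M)$ for all $i\le r$.

Suppose that these inequalities hold. As $\cF_v$ is invariant under $\GL_d(\mathbb K_v)$, the triangle inequality shows that
\[
|m(w^{-1}F)-m(F)|\le1/4\qquad\mbox{for all }w\in Q^M,\ F\in\cF_v .
\]
If such a $w$ had $\ell(w)=2t>2\tau_v$, then the set $F=N(u',t)$ from \eqref{e:contr} would satisfy $m(F)\le q_0$ and $m(w^{-1}F)\ge1-q_0$. This is impossible. Thus $\log R_v(Q)\le2\tau_v/M$.

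On the exceptional event we use the trivial bound
\[
\log R_v(Q)\le d\max_i\ell(g_i)\le2d\tau_v+d\sum_{i\le r}(\ell(g_i)-2\tau_v)_+ .
\]
Together with \eqref{e:tail} and $\tau_v\ll I_v$, this gives
\[
\E\big[\log R_v(Q);\ g_1,\dots,g_r\in S\big]\ll\big(M^{-1}+M\eta(k)+2^{-k}\big)I_v .
\]
Sum over $v$ and use \eqref{e:sumI}. Choosing first $M$ and then $k$ sufficiently large completes the proof. \hfill$\Box$

\subsection*{Proof of Theorem \ref{t:core}}

The hypotheses pass from $\mu$ to $\check\mu*\mu$, so we may assume that $\mu$ is symmetric. Let $\theta=\theta(d)$ be small, to be specified, and take $k$ from Lemma \ref{l:main}. Put $\alpha=\beta^{1/(2k)}$. We may assume that $\beta$, and hence $\alpha$, is sufficiently small in terms of $d$. Suppose for contradiction that $\|\mu\|_\PP>\alpha$, and take the triple given by Lemma \ref{l:ext}. By (T2) and (T3),
\begin{equation}\label{e:gen}
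\Prob(g_1,\dots,g_r\in S\mbox{ and every $D$ of them are linearly independent})\ge1/2 .
\end{equation}

We first pass to a global field. In characteristic zero let $\mathbb K_0=\Q$. In characteristic $p$ we have $\mu(S)\ge\alpha^k/2>\beta$, so $S$ lies in no set $a\,\SL_d(\overline\F_p)\,b$. Choose a basis $\gamma_1,\dots,\gamma_D$ in $S$. By Lemma \ref{l:coord}(ii) there is $\gamma_{D+1}\in S$ such that some product of the $\gamma_1^{-1}\gamma_i$, $i\le D+1$, has trace $T$ transcendental over $\F_p$. Let $\mathbb K_0=\F_p(T)$.

The triple involves finitely many matrices and points. All that matters about them is which of them coincide, which relations $\gamma x=x'$ hold, and which sets of the matrices, or of their inverses, are linearly dependent. This is expressed by finitely many polynomial equations and inequations. By the Nullstellensatz, a homomorphism over $\mathbb K_0$ from the ring generated by the coordinates to $\overline{\mathbb K}_0$ preserves all of them. So we may assume that the triple is defined over a global field.

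In characteristic zero, \eqref{e:gap} and \eqref{e:gen} give $\widehat H\gg1$. In characteristic $p$ we have $\widehat H>0$, because $T$ has positive height and $r\ge D+1$.

Next we choose coordinates. By \eqref{e:gen} and the monotonicity of $\hh$, there is a basis $\gamma_1,\dots,\gamma_D$ in $S$, possibly a different one, with
\[
\E\big[\hh[\gamma_1,\dots,\gamma_D,g];\ g\in S\big]\le4\widehat H .
\]
Apply Lemma \ref{l:coord}(i) with $b_i=\gamma_1^{-1}\gamma_i$, and change coordinates so that $g$ becomes $a\gamma_1^{-1}ga^{-1}$. Then $H\ll\widehat H+\iota$. Lemma \ref{l:main} now gives
\[
\widehat H\le C\theta\,(\widehat H+\iota),
\]
where $C$ depends only on $d$. For sufficiently small $\theta$ this contradicts the lower bound on $\widehat H$, in either characteristic. \hfill$\Box$

\subsection*{Proof of Lemma \ref{l:ext}}

Write $B_{f_1,f_2}(\gamma)=\sum_xf_1(x)f_2(\gamma x)$. There are a finite set $X\subset\PP$ and unit vectors $f_1,f_2\ge0$ supported on $X$ with $\|B_{f_1,f_2}\|_{L^1(\mu)}\ge\alpha$. Among all non-negative unit vectors supported on $X$, choose $f_1,f_2$ to maximise
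\[
\Lambda=\|B_{f_1,f_2}\|_{L^k(\mu)},
\]
and write $B=B_{f_1,f_2}$. Then $\Lambda\ge\alpha$ and $0\le B\le1$. Define
\[
\Prob(g=\gamma,\,Y=x)=\Lambda^{-k}\mu(\gamma)B(\gamma)^{k-1}f_1(x)f_2(\gamma x),\qquad Z=gY .
\]
The law of $g$ is $\nu=(B/\Lambda)^k\mu\le\alpha^{-k}\mu$. Since $\mu$ is symmetric, this gives (T3).

For $b\ge0$ we have $\E[b(Y)\,|\,g]=B_{bf_1,f_2}(g)/B(g)$. By maximality,
\[
\big\|\E[b(Y)\,|\,g]\big\|_{L^k(\nu)}\le\Lambda^{-1}\|B_{bf_1,f_2}\|_{L^k(\mu)}\le\|bf_1\|_2 .
\]
In particular $\E\,b(Y)\le\|bf_1\|_2$. Taking $b=1\pm\epsilon1_{\{x\}}$ and letting $\epsilon\to0$ shows that $m=f_1^2$. The same argument applies to $Z$ and gives $m'=f_2^2$. This proves (T1).

Finally, let $S=\{\gamma:\ \mu(\gamma)>0,\ B(\gamma)\ge\alpha^2\}$. Its complement has $\nu$-measure at most $(\alpha^2/\Lambda)^k\le\alpha^k$, which gives (T2). \hfill$\Box$

\subsection*{Proof of Lemma \ref{l:vc}}

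By (T1) and H\"older's inequality, for all sets $E,F$,
\begin{equation}\label{e:hyp}
\Prob(g\in E,\,Y\in F)\le\nu(E)^{1-1/k}m(F)^{1/2}.
\end{equation}

(i) We may assume $0<q\le1$. Put $F^0_\gamma=\emptyset$, and for $j\ge1$ let $F_\gamma^j$ be a nearest point to $F_\gamma$ in a $2^{-j}q$-net given by Haussler's theorem. As $m$ is finitely supported, $F_\gamma^j$ agrees with $F_\gamma$ on its support for large $j$. So on this support $F_\gamma$ is covered by the sets $F^j_\gamma\triangle F^{j-1}_\gamma$, $j\ge1$.

Fix $j$. As $\gamma$ runs over $E$, the $j$th of these sets takes at most $L_j=(C_V2^j/q)^{2V}$ values, each of measure at most $3\cdot2^{-j}q$. Partition $E$ accordingly, apply \eqref{e:hyp} to each part, and add up using H\"older's inequality. Summing over $j$ we get
\[
\Prob(g\in E,\,Y\in F_g)\le\nu(E)^{1-1/k}\sum_{j\ge1}L_j^{1/k}(3\cdot2^{-j}q)^{1/2}.
\]
For $k\ge8V$ the last sum is $O_V(q^{1/4})$.

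(ii) Let $\rho=\E\,m(F_g)$. Then $m(F_g)>\sqrt\rho$ with probability at most $\sqrt\rho$. Apply (i), with $q=\sqrt\rho$, to the remaining values of $g$.

(iii) Fix a set $F$ and $0<\epsilon\le1$, and apply (T1) to $b=1\pm\epsilon(1_F-m(F))$. We have $\|b\|^2_{L^2(m)}\le1+\epsilon^2$, so Markov's inequality gives
\[
\Prob\big(|\Prob(Y\in F\,|\,g)-m(F)|>\epsilon\big)\le2(1+\epsilon^2)^{-k/2}.
\]
Use this for every member of an $\epsilon$-net of $\cF$. Now let $F_\gamma$ attain the supremum in (iii) when $g=\gamma$, and let $F'_\gamma$ be a nearest member of the net. The sets $F_\gamma\triangle F'_\gamma$ belong to a family of VC dimension $O_V(1)$. For large $k$, part (i) gives $\Prob(Y\in F_g\triangle F'_g)\ll_V\epsilon^{1/4}$. So the expectation in (iii) is
\[
\ll_V\epsilon^{1/4}+\epsilon^{-V}(1+\epsilon^2)^{-k/2}.
\]
Take $\epsilon=k^{-1/4}$. \hfill$\Box$

\subsection*{Proof of Lemma \ref{l:coord}}

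The discriminant of the characteristic polynomial is a non-zero polynomial of bounded degree on $\Mat_d$. So some $z=\sum c_ib_i$ has distinct eigenvalues $\lambda_1,\dots,\lambda_d$, where the $c_i$ are bounded integers in characteristic zero and elements of $\overline\F_p$ otherwise. The trace form on $\Mat_d$ is non-degenerate. Hence Cramer's rule expresses the matrix of left multiplication by $z$, in the basis $(b_i)$, through $\tr(b_ib_j)$ and $\tr(zb_ib_j)$. The $\lambda_j$ are eigenvalues of this matrix.

The matrix $e=\prod_{j\ge2}(z-\lambda_j)$ has rank one, say $e=y\varphi$ for a column $y$ and a row $\varphi$. Choose $d$ of the columns $b_iy$ and $d$ of the rows $\varphi b_j$ to form bases. With these indices let $W(x)$ be the matrix with entries $\varphi b_jxb_iy=\tr(eb_jxb_i)$. Then $W(1)^{-1}W(x)=axa^{-1}$, where $a^{-1}$ is the matrix formed by the chosen columns.

Thus the entries of $axa^{-1}$ are obtained from the $c_i$ and the traces of products of bounded length in $b_1,\dots,b_D,x$ in $O(1)$ steps. Each step is a field operation or takes a root of a monic polynomial of bounded degree. Both claims follow. \hfill$\Box$

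\section{Growth in linear groups}

\subsection{Escape from hyperplanes}

To apply Theorem \ref{t:core} we need to pass from subgroups to hyperplanes. This is a standard escape argument.

\begin{lemma}\label{l:esc}
Let $G$ be a connected algebraic group over an algebraically closed field, and let $\rho:G\to\SL_d$ be an irreducible representation with $d\ge2$. Suppose that a measure $\mu$ on $G$ gives mass at most $\beta$ to every coset of a proper algebraic subgroup and, in characteristic $p$, to every set $\rho^{-1}(a\,\SL_d(\overline\F_p)\,b)$. Then $\|\mu\|_{\PP^{d-1}}\ll\beta^c$, with constants depending only on $d$.
\end{lemma}

\begin{proof}
The measure $\sigma=\check\mu*\mu$ satisfies the same hypotheses, as do its convolution powers. Let $x_j$ have law $\rho(\sigma^{*j})$. For $0\le j<d^2$ let $p_j$ be the maximum of $\Prob(x_j\in W)$ over subspaces $W\subset\Mat_d$ of dimension at most $j$. Then $p_0=0$.

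If such a $W$ is invariant under left multiplication by $\rho(G)$, then by Burnside's theorem it is a proper left ideal, and $\Prob(x_j\in W)=0$. Otherwise its stabiliser is a proper algebraic subgroup. Let $g,g'$ have law $\sigma$, independently of each other and of $x_{j-1}$. By Cauchy--Schwarz,
\[
\Prob(x_j\in W)^2\le\Prob\big(x_{j-1}\in\rho(g)^{-1}W\cap\rho(g')^{-1}W\big)\le p_{j-1}+\beta,
\]
since the two subspaces coincide with probability at most $\beta$. By induction $p_j\le2\beta^{2^{-j}}$. Apply Theorem \ref{t:core} to $\rho(\sigma^{*j})$ with $j=d^2-1$.
\end{proof}

\subsection{Proofs of Theorems \ref{t:growth}, \ref{t:kesten} and \ref{t:action}}

\begin{proof}[Proof of Theorem \ref{t:growth}]
Suppose first that $1\in A$. We find a measure $\mu$ on $A^N$ with $\|\mu\|\le|A|^{-c}$. By \eqref{e:cs} this gives the second claim.

If $|A|=O(1)$, let $\mu$ be uniform on $A$. By \cite{Br2}, a bounded power of $A^{-1}A$ contains two generators of a free group. A bounded convolution power of $\check\mu*\mu$ gives mass $\gg1$ to each of them and to their inverses. Hence $\|\mu\|\le1-c$.

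Now let $|A|$ be large. Let $\rho:G\to\SL_d$ be the adjoint representation, and $D=d^2$. It is irreducible, and $\rho(G)$ is simple as an abstract group. The set $A'=\rho(A)$ has size $\gg|A|$, and no two of its elements are proportional. Choose a non-zero subspace $W\subseteq\Mat_d$ maximising
\[
|A'\cap W|\cdot|A'|^{-(\dim W-1)/D},
\]
and put $P=A'\cap W$. Comparison with $W=\Mat_d$ shows that $|P|\ge2$. By maximality, a proper subspace of $W$ contains at most $|A'|^{-1/D}|P|$ elements of $P$.

We claim that $Px_1P\cdots x_jP$ spans $\Mat_d$ for some $j<D$ and $x_1,\dots,x_j\in(A')^D$. Let $U\ne\Mat_d$ be the span of such a product set. It suffices to find $x\in(A')^D$ for which the span of $UxP$ has larger dimension. Suppose there is none. Fix distinct $b,b'\in P$ and put $z=b'b^{-1}$. Then $Uxb=Uxb'$, that is $Uxzx^{-1}=U$, for all $x\in(A')^D$.

The spans of $\{xzx^{-1}:\ x\in(A')^i\}$ increase with $i$ and stabilise by $i=D$. The limit is invariant under conjugation by $A'$, hence by $\rho(G)$. So $U$ is stable under right multiplication by all conjugates of $z$, which generate $\rho(G)$. Thus $U$ is a right ideal containing an invertible matrix, a contradiction. This proves the claim.

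Choose $b_0,\dots,b_j$ independently and uniformly in $P$. A non-zero linear form, evaluated at $b_0x_1b_1\cdots x_jb_j$, is a non-zero multilinear form on $W^{j+1}$. Fixing the variables one at a time, we see that it vanishes with probability at most $D|A'|^{-1/D}$. Lift the law of this product to a measure $\mu$ on $A^N$, where $N=D^2+D$. Theorem \ref{t:core} and \eqref{e:herz}, applied to an orbit map $G\to\PP^{d-1}$, give $\|\mu\|\ll|A|^{-c}$. As $|A|$ is large, the implied constant can be removed by decreasing $c$.

It remains to prove the first claim, for any $A$. The sequence $|A^n|$ is non-decreasing and submultiplicative. So $\omega=\lim|A^n|^{1/n}$ does not change when $1$ is added to $A$, and $|A^n|\ge\omega^n$ for all $n$. Iterating the second claim gives $\omega\ge|A|^{c/N}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:kesten}]
The lower bound was explained in the introduction. We may assume that $\F$ is algebraically closed. Let $\|\mu\|>\alpha$, choose $f_1,f_2$ witnessing this, and put
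\[
S=\Big\{g:\ \mu(g)>0,\ \sum_xf_1(x)f_2(gx)\ge\alpha/2\Big\}.
\]
Then $\mu(S)\ge\alpha/2$, and \emph{every} measure supported on $S$ has norm at least $\alpha/2$. The latter property survives passing to a subset, and translating $S$ together with $\mu$. We shall do this $O(1)$ times, each time keeping a proportion $\gg\alpha^C$ of the mass, until $S$ lies in an amenable subgroup. This will give $\beta\gg\alpha^{O(1)}$, as required.

Suppose that $S$ lies in an algebraic subgroup $H$, initially $\GL_d$. Let $G_1\times\dots\times G_l$ be the adjoint semisimple quotient of its identity component, with the $G_i$ simple and $l\ge0$. The elements of $H$ acting on this quotient by inner automorphisms form a subgroup $H_1$ of index $O(1)$. Passing to a coset, we may assume $S\subset H_1$. We obtain surjective homomorphisms $\phi_i:H_1\to G_i$, whose common kernel is virtually solvable.

Consider $i=1,\dots,l$ in turn. Let $\rho_i$ be a non-trivial composition factor of the adjoint representation of $G_i$. It has bounded dimension, and it is injective because $G_i$ is simple as an abstract group. Restrict $\mu$ to $S$, normalise it and push it forward by $\phi_i$. By \eqref{e:herz}, the resulting measure has norm at least $\alpha/2$ on the projective space of $\rho_i$. By Lemma \ref{l:esc} it gives mass $\gg\alpha^C$ to a coset of a subgroup $L_i\subset G_i$ which is either proper algebraic or locally finite. So we may assume that $S\subset\phi_i^{-1}(L_i)$.

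If $L_i$ is proper algebraic, start again with $\phi_i^{-1}(L_i)$ in place of $H$. The dimension has dropped, so this happens at most $d^2$ times. In the end all the $L_i$ are locally finite. Then $S$ lies in $\bigcap_i\phi_i^{-1}(L_i)$, read as $H_1$ if $l=0$. This group has a virtually solvable normal subgroup with locally finite quotient, so it is amenable.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:action}]
The norm is the supremum of the norms on the orbits, so let $X=G/H$ with $H$ a proper algebraic subgroup. By \eqref{e:herz} and Lemma \ref{l:esc}, it suffices to show that $H$ fixes a line in a non-trivial irreducible representation of $G$ of bounded dimension. For this it is enough to find a line, in any representation of bounded dimension, which is fixed by $H$ and not by $G$. Indeed, such a line has a non-zero projection to some non-trivial irreducible summand.

If the identity component $H^\circ$ is not normal in $G$, take the top exterior power of its Lie algebra, inside the exterior algebra of the Lie algebra of $G$. If $H^\circ$ is normal, then $H$ acts through a finite group on some simple ideal $\mathfrak g_1$ of the Lie algebra of $G$. By Jordan's theorem some line in $\mathfrak g_1$ has an $H$-orbit of size $j=O(1)$. The product of the lines in this orbit is a line in ${\rm Sym}^j\mathfrak g_1$ fixed by $H$. If the connected group $G$ fixed it, it would fix each factor, contrary to the irreducibility of $\mathfrak g_1$.
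\end{proof}

\subsection{Applications to diameter, rapid decay and sum-product type questions}

\begin{proof}[Proof of Corollary \ref{c:diam}]
It suffices to consider primes $p\in[x/2,x]$, with $x$ large in terms of $A$. By Theorem \ref{t:growth} there is $n\ll\log x/\log|A|$ such that $A^n$ contains a set $B$ of size $\lceil x^{1/4}\rceil$. For each pair of distinct elements of $B$ choose a non-zero entry of their difference. Its numerator has size $x^{O_A(1)}$, so it is divisible by $O_A(1)$ of our primes. Hence reduction modulo $p$ is injective on $B$ for all but $O_A(\sqrt x)$ of them.

By strong approximation \cite{MVW}, $A$ generates $\SL_d(\F_p)$ for all large $p$. Starting from a set of size at least $p^{1/4}$, boundedly many applications of Theorem \ref{t:prod} show that $A^{O(n)}$ reduces onto the whole group.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:rd}]
We first check that an amenable subgroup $H\subset\Gamma$ has $O_\Gamma(R^d)$ elements in the ball of radius $2R$. By the Tits alternative $H$ is virtually solvable. Using also Selberg's lemma, we may pass to a subgroup of index $O_\Gamma(1)$ and assume that $H$ is torsion-free and triangular over $\C$. The logarithms of the moduli of the diagonal entries define a homomorphism $H\to\R^d$. As $\Gamma$ is cocompact, the translation lengths of its elements of infinite order are bounded below. So this homomorphism is injective, with a $\gg_\Gamma1$ separated image. The ball maps into a Euclidean ball of radius $O_\Gamma(R)$, and the count follows.

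Hence a coset of an amenable subgroup meets the ball of radius $R$ in $O_\Gamma(R^d)$ points. By Theorem \ref{t:kesten}, convolution by the indicator function of a subset $A$ of this ball has norm $\ll_\Gamma R^d|A|^{1-c}$. Take $1<s<1/(1-c)$. We may assume that $f\ge0$ and $\|f\|_s=1$. Then $f=\int_0^11_{\{f>t\}}\,dt$ and $|\{f>t\}|\le t^{-s}$. So convolution by $f$ has norm $\ll_\Gamma R^d\int_0^1t^{-s(1-c)}dt\ll R^d$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:mob}]
A proper algebraic subgroup of $\PGL_2(\C)$ has a subgroup of index at most $60$ which fixes a point of $\PP^1$. So Theorem \ref{t:action} applies to the uniform measure on $L$, with $\beta=60M/|L|$. Testing against the indicator functions of $U$ and $V$ gives \eqref{e:mob}.

For \eqref{e:sp}, let $L$ consist of the $|A|^2$ maps
\[
x\to\frac1{x-a}+a',\qquad a,a'\in A .
\]
At most $|A|$ of them send a given point of $\PP^1$ to a given point. The map above sends $b+a$ to $b^{-1}+a'$ for each $b\in B$. With $U=B+A$ and $V=B^{-1}+A$, estimate \eqref{e:mob} gives
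\[
|A|^2|B|\le I(U\times V,L)\ll|A|^{2-c}\sqrt{|U||V|},
\]
and \eqref{e:sp} follows.
\end{proof}

\end{document}
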